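\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmU}{Theorem U}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\bfP}{\mathbf P}
\newcommand{\bfE}{\mathbf E}
\newcommand{\la}{\lambda}
\newcommand{\lst}{\lambda^{C_*}}
\newcommand{\hz}{\hat\zeta}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The low temperature Coulomb gas on a torus: perfect freezing}
\author{Claude}
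\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $n$ logarithmically repelling charges on a flat torus at inverse temperature $\beta\ge(\log n)^A$, where $A$ is a large constant. If the torus is hexagonal and accommodates Abrikosov's triangular lattice, we prove that with high probability the gas is a perfect single crystal: there are no defects, and every particle lies within $o(1)$ lattice spacings of its own site of one lattice. This is false for $\beta\le c\log n$. On a general torus, the gas is a small thermal perturbation of a configuration of almost minimal energy. The main step is to show that the free energy of the vibrations about a defective crystal is independent of the crystal, up to a polylogarithmic error per unit of defect energy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Fix a lattice $\Gamma\subset\R^2$ of covolume one, and let $\T=\R^2/\sqrt n\,\Gamma$, a torus of area $n$. Let $G$ be the solution of $-\Delta G=\delta_0-1/n$ with mean zero. The Hamiltonian of a configuration $X=\{x_j\}_1^n\subset\T$ and the Boltzmann--Gibbs measure are
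$$H(X)=\sum_{j\ne k}G(x_j-x_k),\qquad d\bfP_n^\beta=\frac1{Z_n^\beta}e^{-\beta H}\,dx_1\cdots dx_n .$$
This is the planar Coulomb gas with periodic boundary conditions, scaled to unit density. We write $\Lambda$ for the triangular lattice of covolume one. Its spacing is $a=2^{1/2}3^{-1/4}$.

Ameur and Romero \cite{AR}, following \cite{A}, showed that a Coulomb gas in an external field is uniformly separated and equidistributed when $\beta\ge c\log n$. They predicted a \emph{perfect freezing} as $c\to\infty$, and asked to what extent Abrikosov's lattice emerges. At that time the question was open even for $\beta=\infty$. The zero temperature obstacle has since been removed by the following theorem.

For a radial Schwartz function $W$ put
$$\D_W(X)=\sum_{x\in X}\ \sum_{y\in\tilde X\setminus\{x\}}W(x-y)-n\sum_{y\in\Lambda\setminus\{0\}}W(y),$$
where $\tilde X\subset\R^2$ is the periodic lift of $X$. Let $p_t$ be the planar heat kernel.

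\begin{thmU}[{\cite[Theorem 1.1]{O}, for Gaussians and periodic sets}]
We have $\D_{p_t}(X)\ge0$ for every $t>0$ and every $X$.
\end{thmU}

The preprint \cite{O} is computer-assisted, and a Lean formalization of this statement accompanies it. We use the theorem as a black box. As in \cite{PS}, we define the \emph{excess energy}
$$\E(X)=\int_0^\infty\D_{p_t}(X)\,dt\ge0,\qquad \E_n^*=\min_X\E(X).$$
It differs from $H(X)$ by a constant.

Knowing the ground state says little about whether a random sample has defects. A typical sample has excess energy about $n/\beta$, enough to pay for $n/\beta$ of them. The usual comparison of energy with entropy therefore excludes defects only when $\beta\gtrsim n\log n$. Our main result replaces $n\log n$ by a power of $\log n$.

We say that $\T$ is \emph{commensurate} if $\Gamma=\Lambda$ and $n=p^2+pq+q^2$ for some integers $p,q$. Then $\sqrt n\,\Gamma$ is contained in one or more rotated copies of $\Lambda$. A \emph{perfect crystal} is the image in $\T$ of a translate of such a copy.

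\begin{thm}\label{main} \emph{(``Perfect freezing'')}
There are constants $A$ and $n_0$ with the following property. Suppose that $\T$ is commensurate, $n\ge n_0$ and $\beta\ge(\log n)^A$. Then, with probability at least $1-n^{-2}$, there is a perfect crystal $\{y_j\}_1^n$ such that
$$\max_{1\le j\le n}|x_j-y_j|\le\beta^{-1/3}.$$
\end{thm}

\begin{rem}
By the Borel--Cantelli lemma, for almost every family of samples all Voronoi cells are eventually hexagons, and the minimal distance between particles tends to $2^{1/2}3^{-1/4}$. This is the value singled out in \cite[Section 7]{AR}. There is also full positional order: $n^{-1}|\sum_je^{ik\cdot x_j}|\to1$ for the shortest Bragg vectors $k$ of the crystal.
\end{rem}

The hypothesis is optimal except for the value of $A$.

\begin{prop}\label{sharp}
There is $c>0$ such that, for commensurate tori and $\beta\le c\log n$, the probability that $\max_j|x_j-y_j|\le a/20$ for some perfect crystal tends to $0$.
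\end{prop}

On other tori the ground states may be strained or defective. The gas then freezes onto configurations that are almost as good as a ground state.

\begin{thm}\label{general} \emph{(``Freezing on any torus'')}
For each $\Gamma$ there are $A$, $C$ and $n_0$ such that the following holds with probability at least $1-n^{-2}$, whenever $n\ge n_0$ and $\beta\ge(\log n)^A$. We have $x_j=y_j+v_j$, where $Y=\{y_j\}_1^n$ and $v$ satisfy
$$\E(Y)\le\Big(1+\frac1{\log n}\Big)\E_n^*+\beta^{-1/2},\qquad |v_j-v_k|\le\beta^{-1/3}|y_j-y_k| .$$
Moreover, $X$ has at most $C\E_n^*$ non-hexagonal Voronoi cells.
\end{thm}

Note that $\E$ is the total excess energy, not the excess per particle.

The difficulty lies in the entropy of the vibrations. It is of order $n$, while a defect costs only about $\beta$. We must therefore compare the entropies of two crystals with different topologies, with an error that is polylogarithmic per defect. Cutting and regluing is too crude, since its cost is the length of the cuts between dislocations. The harmonic approximation is also too crude, since its error is of order $n/\beta$. Instead we describe the vibrations by a local displacement composed with an almost area-preserving map of $\T$. In these variables perturbation theory can be carried to order $\log n$, and each of its terms is insensitive to the topology of the crystal.

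\subsection{Plan of this paper}
Section \ref{stab} contains a priori bounds, a stability estimate for $\Lambda$, and a count of low energy configurations. Section \ref{coord} introduces the coordinates. In Section \ref{diag} we estimate a general diagram, and in Section \ref{normal} we express the energy through diagrams. The free energy of the vibrations is compared in Section \ref{free}. The main results are proved in Section \ref{proofs}. Section \ref{concl} discusses related work.

\subsection*{Notational conventions}
Throughout, $n$ is large and $\la=\log n$. Constants $c,C$ depend only on $\Gamma$. A large parameter $N$ appears in Section \ref{normal}. Constants $C_*$ may depend on $N$, and $A$ is chosen last. Constants may change from line to line. A bar denotes the mean over $\T$.

We identify Fourier multipliers with their symbols, and homogeneous symbols are set to $0$ at $k=0$. The projection onto gradients is $P=\nabla\Delta^{-1}\dv$. Its norm on the H\"older space $C^{1/2}(\T)$ is at most $C\la$.

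Fix a radial Gevrey function $0\le\chi\le1$ of order $2$, with $\chi(k)=1$ for $|k|\le1/8$ and $\chi(k)=0$ for $|k|\ge1/4$. Put $\chi_+(k)=\chi(k/4)$. The nonzero frequencies of a $\Lambda$-periodic function exceed $6$, so $\chi(k/16)$ maps such a function to its mean.

Kernels of multipliers such as $\chi_+$ and $(1-\chi)P$ decay like $e^{-c\sqrt r}$. When convenient we truncate them at $\la^5$ times their length scale. This changes all quantities below by $O(e^{-\la^2})$, and we omit these errors.

\section{Separation and stability}\label{stab}

\subsection{A priori bounds}
Call $X$ \emph{$\kappa$-admissible} if its points are $1/\kappa$-separated, every disc of radius $\kappa$ meets $X$, and the \emph{forces} $\sum_{k\ne j}\nabla G(x_j-x_k)$ have modulus at most $\kappa$. The next lemma is in the spirit of \cite{A,AR}.

\begin{lem}\label{apriori}
There is $\kappa$ such that every minimizer of $H$ is $\kappa$-admissible. If $\beta\ge\la^2$, a sample is $\kappa$-admissible with probability at least $1-n^{-10}$.
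\end{lem}

\begin{proof}
Let $h_j=2\sum_{k\ne j}G(\cdot-x_k)$. Since $\Delta h_j\le2$, the mean of $h_j$ over the disc of radius $\beta^{-1/2}$ about its minimum point is at most $\min h_j+1/\beta$. By Jensen's inequality, $\int e^{-\beta(h_j-\min h_j)}\ge c/\beta$. Hence, outside an event of probability $Cn^2\beta e^{-\beta}$, we have $h_j(x_j)\le\min h_j+1$ for all $j$. Minimizers also have this property. We show that it implies admissibility.

Averaging $h_j$ over the unit circle about $x_j$ gives $\sum_{k\neq j}\log^+(1/|x_j-x_k|)\le C$. This is separation. Harnack's inequality then gives $h_j-\min h_j\le C$ and $|\nabla h_j|\le C$ on small disjoint discs $B_j=B(x_j,c)$. This bounds the forces.

Finally let $\dist(z,X)\ge3$. Put $h=2\sum_kG(\cdot-x_k)$ and $p=2G*1_{B(z,2)}$. Then $h+p$ is subharmonic off $X$, so its maximum outside $\bigcup B_j$ is attained at some $w\in\partial B_j$. Since $h_j(w)\le h_j(z)+C$,
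$$p(z)-p(w)\le C+2G(w-x_j)-2G(z-x_j).$$
With $d=|z-x_j|$ this gives $4\log d\le C+\pi^{-1}\log d$. Thus $d\le C$.
\end{proof}

From now on \emph{admissible} means $2\kappa$-admissible. Fix a smooth radial probability density $\vartheta$ supported in $B(0,1/(16\kappa))$. The \emph{electric field} of $X$ is
$$E_X=\nabla\Delta^{-1}\Big(\sum_{x\in X}\vartheta(\cdot-x)-1\Big).$$
If $X$ is $4\kappa$-admissible, Newton's theorem gives $H(X)=\|E_X\|_2^2+\text{const}$, and shows that $-E_X(x_j)$ is the force at $x_j$. The derivatives of $E_X$ are singular integrals of bounded smooth functions. Hence $\|E_X\|_{C^j}\le C_j\la$ for each $j$. We write
$$E^\flat=\chi E,\qquad E^\sharp=(1-\chi)E .$$
The field $E^\sharp$ depends only on nearby particles.

\subsection{Sums of local functions}
An admissible $X$ has a Delaunay triangulation whose edges are comparable to $1$ and whose angles are bounded below. We fix one and define
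$$S(X)=\sum_{e}(|e|-a)^2,$$
the sum over its edges. There are $2n$ triangles, of total area $n$. Expanding each area about the equilateral triangle gives
\begin{equation}\label{area}
\Big|\sum_e(|e|-a)\Big|\le CS(X).
\end{equation}

Let $R\ge2\kappa$. Let $S_x$ be the sum of $(|e|-a)^2$ over the lifted edges in $B(x,50R)$, so that $\sum_xS_x\le CR^2S(X)$. For small $\iota>0$, call $x\in X$ \emph{$(R,\iota)$-regular} if $S_x\le\iota^2$.

Near a regular point all triangles are almost equilateral, so six meet at each vertex. There is then a piecewise affine developing map $\Theta$ on $B(x,40R)$ which takes them to triangles of $\Lambda$. The rigidity theorem of \cite{FJM} states that
$$\min_{O\in SO(2)}\int|D\Theta-O|^2\le C\int\dist^2(D\Theta,SO(2)),$$
with the same $C$ for all discs. Here $D\Theta$ is constant on triangles. Hence, after a rigid motion, $X$ agrees in $B(x,30R)$ with $\Lambda_d=\{y+d(y):y\in\Lambda\}$, where $d(0)=0$ and
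\begin{equation}\label{fjm}
\Lip(d)^2+\sum_{e\subset B(0,20R)}|d(e_+)-d(e_-)|^2\le CS_x .
\end{equation}

\begin{lem}\label{taylor}
Let $\varphi$ be an isometry invariant function of a planar set with a marked point, depending only on the points within distance $R$ of the mark. Suppose that, for $\Lip(d)\le C\iota$, the map $d\mapsto\varphi(\Lambda_d,0)$ and its first two derivatives with respect to the seminorm $\Lip$ are bounded by $1$. Let $|\varphi_x|\le1$ for $x\in X$, with $\varphi_x=\varphi(\tilde X,x)$ when $x$ is $(R,\iota)$-regular. Then
$$\Big|\sum_{x\in X}\varphi_x-n\varphi(\Lambda,0)\Big|\le C\iota^{-2}R^2S(X).$$
\end{lem}

\begin{proof}
There are at most $C\iota^{-2}R^2S$ irregular points, and we discard them.

The derivative of $\varphi$ at $d=0$ vanishes on infinitesimal rigid motions. By Korn's inequality on a lattice hexagon of radius about $2R$, it has the form $\sum_ek_e\epsilon_e(d)$. Here $\epsilon_e$ is the linearized elongation of $e$, and $\sum k_e^2\le C$. Thus $\sum|k_e|\le CR$. By averaging we may take $k$ invariant under the point group of $\Lambda$. For regular $x$, \eqref{fjm} now gives
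$$\varphi_x=\varphi(\Lambda,0)+\sum_ek^x_e(|e|-a)+O(S_x),$$
where $k^x$ is $k$ transported by the developing map.

Sum over the regular $x$. Overlapping developing maps differ by symmetries of $\Lambda$, so the total coefficient of each edge is $O(R)$. It equals the constant $\frac13\sum k_e$ if all points within distance $3R$ of the edge are regular. By \eqref{area}, this constant contributes $O(RS)$. There are at most $C\iota^{-2}R^2S$ other edges. For these we use $R\,||e|-a|\le1+R^2(|e|-a)^2$.
\end{proof}

We also need a simpler statement for a tensor field $\tau(z,X)$. Suppose that $\tau$ is bounded by $1$. Near regular points, suppose that it has range $R$, commutes with isometries, and is $1$-Lipschitz in $d$. Suppose finally that $\tau(\cdot,\Lambda)$ is a constant isotropic tensor $\tau_0$. Then \eqref{fjm} gives directly
\begin{equation}\label{ltwo}
\|\tau-\tau_0\|_2^2\le C\iota^{-2}R^2S(X).
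\end{equation}
Recall that a tensor of rank at most $5$ which is invariant under the point group of $\Lambda$ is isotropic. An invariant vector, pseudoscalar or tensor of rank $3$ is zero.

\subsection{Stability}
Estimates of the following kind are announced in \cite{MS}, on the basis of a computer-assisted calibration. We deduce the version we need from Theorem U and a short-range potential of the type used by Theil \cite{Th}.

\begin{prop}\label{coercive}
For admissible $X$ we have $S(X)+\|E_X^\flat\|_2^2\le C\E(X)$.
\end{prop}

\begin{proof}
Put $\|W\|_*=\sup(1+|z|)^8(|W|+|\nabla W|+|\nabla^2W|)$. Applying Lemma \ref{taylor} to dyadic pieces of $W$ gives
\begin{equation}\label{DW}
|\D_W(X)|\le C\|W\|_*S(X).
\end{equation}

Take a small $\epsilon$, a large $M_0$, and a smooth radial $W_0$ with the following profile. It is at least $M_0$ on $[0,a-2\epsilon]$, nonnegative on $[0,a-\epsilon]$, and zero on $[a+\epsilon,\infty)$. On $[a-\epsilon,a+\epsilon]$ it is at least $-1+(r-a)^2$, and $W_0(a)=-1$. Then
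$$\D_{W_0}(X)=\sum_x\Big(6+\sum_{y\ne x}W_0(x-y)\Big).$$
Call a pair \emph{close} if its distance is at most $a-2\epsilon$. If $B(x,3a)$ contains no close pair, then at most six points have distance in $[a-\epsilon,a+\epsilon]$ from $x$. If there are fewer than six, the term of $x$ is at least $1$. If there are six, they are the Delaunay neighbours of $x$, and the term is at least $\sum_{e\ni x}(|e|-a)^2$. The remaining $x$ are paid for by the close pairs, since $M_0$ is large. Hence $\D_{W_0}\ge cS$.

The functions $\int_s^{s'}p_t\,dt$, $0<s<s'$, span a dense subspace of the radial Schwartz class. Indeed the closure contains the $t$-derivatives of $p_t$, and hence the Laguerre functions. Choose $W$ in the span with $\|W-W_0\|_*$ small. By \eqref{DW}, $\D_W\ge cS/2$. By Theorem U, $|\D_W|\le C\E$. Thus $S\le C\E$.

Finally let $\hat W=(1-\chi^2)e^{-|k|^2}/|k|^2$. Poisson summation gives
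$$c\|E^\flat_X\|_2^2\le\frac1n\sum_{k\ne0}\frac{\chi^2e^{-|k|^2}}{|k|^2}\Big|\sum_xe^{ik\cdot x}\Big|^2=\int_1^\infty\D_{p_t}\,dt-\D_W\le C\E .\qedhere$$
\end{proof}

\subsection{Counting}
For $v:Y\to\R^2$ we write $Y+v=\{y+v_y:y\in Y\}$.

\begin{lem}\label{count}
Let $s>0$ and $0<\eta<1$. The admissible configurations with $\E\le s$ can be divided into at most $\exp(C\la(1+s/\eta^2))$ classes, so that any two members of a class have the form $Y$ and $Y+v$ with $\Lip(v)\le\eta$.
\end{lem}

\begin{proof}
At most $Cs$ vertices have degree different from $6$. Mark these and one more vertex, $m$ in all. Making all triangles equilateral produces a flat cone torus. It has a geodesic Delaunay triangulation whose vertices are the marked points; see \cite[Section 3]{T}, where this way of describing triangulations originates. Its $2m$ triangles develop to lattice triangles with sides at most $Cn$. These triangles and their gluing determine the original triangulation, which gives $n^{Cm}$ possibilities. We also record the homotopy classes in $\T$ of two generating edge loops of length at most $2n$. This gives a further factor $n^C$.

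Suppose that $Y$ and $Y'$ have the same data. Then $Y'=Y+v$, where $v$ extends to a piecewise affine function on $\T$. In complex notation, $|Dv|^2=2\det Dv+4|\bar\partial v|^2$. On each triangle, $|\bar\partial v|$ is bounded by a constant times the changes in the side lengths. Since $\int\det Dv=0$,
\begin{equation}\label{korn}
\|Dv\|_2^2\le C(S(Y)+S(Y')).
\end{equation}
Fix one $Y$ for each set of data. Round the $6n$ coordinates of the edge increments of $v$ to the nearest multiple of $c\eta$. By \eqref{korn}, the resulting integer vector has $\ell^1$ norm at most $Cs/\eta^2$. There are at most $\exp(C\la s/\eta^2)$ such vectors, and they define the classes.
\end{proof}

\section{Coordinates near a configuration}\label{coord}

In Sections \ref{coord}--\ref{free} we assume that $\la^A\le\beta\le n^4$. We fix an admissible $Y$ and write $E=E_Y$.

\subsection{Transport of the energy}
Take smooth radial cutoffs $0\le b_1,b_2\le1$. Let $b_1=1$ near the support of $\vartheta$ and $b_1=0$ outside $B(0,1/(8\kappa))$. Let $b_2>0$ on $B(0,4\kappa)$. Put
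$$\theta_y=b_1(\cdot-y)+\Big(1-\sum_{y'}b_1(\cdot-y')\Big)\frac{b_2(\cdot-y)}{\sum_{y'}b_2(\cdot-y')},\qquad Iv=\sum_{y\in Y}v_y\theta_y .$$
The $\theta_y$ form a partition of unity which depends locally and smoothly on $Y$.

If $\Lip(v)$ is small, then $\Psi=\mathrm{id}+Iv$ is a diffeomorphism of $\T$ which is a translation near each particle. Put
$$M=(\det D\Psi)\,D\Psi^{-1}D\Psi^{-T}-1 .$$
Suppose that $Iv=u+r$ and $\det(1+Du)-1=\dv J_0$. Cofactor matrices of gradients are divergence free, so $\det D\Psi-1=\dv J$, where
\begin{equation}\label{J}
J=\operatorname{cof}(1+Du+\tfrac12Dr)^T r+J_0 .
\end{equation}
The pulled back field $\tilde E=D\Psi^T(E_{Y+v}\circ\Psi)$ is a gradient. Changing variables in Poisson's equation gives
\begin{equation}\label{field}
(1+PMP)\tilde E=E-PJ,\qquad \|E_{Y+v}\|_2^2=\ip{\tilde E}{E-PJ}.
\end{equation}
Write $E-PJ=(1+PMP)E-P(J+ME)$. We obtain
\begin{equation}\label{energy}
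H(Y+v)-H(Y)=-\ip E{2J+ME}+\sum_{j\ge0}(-1)^j\ip{J+ME}{P(MP)^j(J+ME)} .
\end{equation}

\subsection{The variables}
Let $\X$ be the disjoint union of $Y$ and $\T$, with counting and Lebesgue measure. Our variable is a function $\zeta=(\xi,\omega)$ on $\X$. Here $\xi:Y\to\R^2$, and $\omega:\T\to\R$ is a pseudoscalar. Put
$$\hz=(\xi,\chi_+\omega),\qquad\|\zeta\|=\sup_\X|\hz| .$$
We let $\chi_+$ act as the identity on functions on $Y$.

For $\|\zeta\|\le\la^{-C}$ define a vector field $u$ of mean zero by
$$\curl u=\chi\omega-\bar\omega,\qquad \dv u=-\chi\det Du .$$
In terms of $F=Du$ this reads
\begin{equation}\label{F}
F=K_1\omega+K_2\det F,\qquad K_1=D\nabla^\perp\Delta^{-1}\chi,\quad K_2=-D\nabla\Delta^{-1}\chi .
\end{equation}
It is solved by iteration in $L^\infty$, and $\|F\|_\infty\le C\la\|\zeta\|$. We set
$$v=\xi+u|_Y,\qquad X(\zeta)=Y+v,\qquad J_0=\nabla\Delta^{-1}(1-\chi)\det F .$$
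The remainder $r=I\xi+(Iu-u)$ is a local linear function of $(\xi,F)$, because
$$(Iu-u)(z)=\sum_y\theta_y(z)\int_0^1F(z+t(y-z))(y-z)\,dt .$$
Thus $J$ and $M$ are local functions of $(\xi,F)$.

The variables are redundant, so we add a Gaussian penalty. Let $M_1$ be the part of $M$ which is linear in $DIv$. Put $w=Iv+M_1E$, which is linear in $v$, and put $T=w-u=r+M_1E$. With $m(k)=1-\chi+\chi^2/|k|$, let
$$g=(1-\chi)\omega-\chi|\nabla|^{-1}\curl T=m(\omega-\bar\omega)-\chi|\nabla|^{-1}\curl w .$$
The \emph{action} is
\begin{equation}\label{action}
\A(\zeta)=\A_Y(\zeta)=H(X(\zeta))-H(Y)+\|g\|_2^2+n|\bar T|^2+\mu n\bar\omega^2 .
\end{equation}
The absolute constant $\mu>0$ is fixed in Section \ref{normal}. Fourier modes of $\omega$ with $|k|>1$ enter only through their squared $L^2$ norm. We leave them out of all integrals, so $d\zeta$ is a finite-dimensional Lebesgue measure.

The definitions give
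\begin{equation}\label{invert}
\begin{gathered}
\omega-\bar\omega=m^{-1}g+\frac{\chi}{m|\nabla|}\curl w,\\
|\nabla|^{-1}\curl T=\frac{1-\chi}{m|\nabla|}\curl w-\frac{\chi}{m|\nabla|}g .
\end{gathered}
\end{equation}
The symbol $\chi/(m|k|)$ is smooth, and equals $1$ near $k=0$.

We measure closeness of configurations by
$$\dist(Y,X)=\inf\Big\{\Lip(v)+\max_y|E_X(y+v_y)-E_Y(y)|\ :\ X=Y+v\Big\}.$$
For small values, this is symmetric and satisfies the triangle inequality up to a factor $2$.

\begin{lem}\label{chart}
Let $\la\beta^{-1/2}\le\eta$ and $\la^C\eta\le\delta\le\la^{-C}$.
\begin{enumerate}
\item If $\|\zeta\|\le\delta$, then $\dist(Y,X(\zeta))\le\la^C\|\zeta\|$.
\item If $\dist(Y,X)\le 4\eta$, then a translate of $X$ equals $X(\zeta)$, where $\|\zeta\|\le\delta$ and $\A(\zeta)=H(X)-H(Y)$.
\item There is $c_{n,\beta}$, independent of $Y$, such that for every translation invariant set $\mathcal O$ of unlabelled configurations,
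$$\int_{\mathcal O\cap\{\dist(Y,\cdot)\le\eta\}}e^{-\beta H}\le 2c_{n,\beta}\,e^{-\beta H(Y)}\int_{\|\zeta\|\le\delta,\ X(\zeta)\in\mathcal O}e^{-\beta\A}\,d\zeta\le2n\int_{\mathcal O}e^{-\beta H}.$$
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{field} and the bound for $P$ on $C^{1/2}$.

For (2), write $X=Y+v$ and prescribe $g=0$, $\bar T=0$, $\bar\omega=0$. This determines $\omega$, the additive constant in $v$, and then $\xi=v-u$. Let us say that a quantity is small if it is $O(\la^C\eta)$ uniformly. By \eqref{invert}, $\chi_+\omega$ and $(1-P)T$ are small. Hence $Du$, $Dr$, their derivatives, and $(1-P)r$ are small.

By \eqref{field}, $PJ-(E-\tilde E)$ is small. At the particles $E-\tilde E$ is a difference of forces, so $PJ$ is small there. The gradient of $PJ=\nabla\Delta^{-1}(\det D\Psi-1)$ is small, so $PJ$ is small everywhere. Now \eqref{J} gives $\|r\|_{C^{1/2}}\le\la^C\eta(1+\|r\|_{C^{1/2}})$. Thus $r$ and $\xi=r|_Y$ are small.

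For (3), the change of variables $(\xi,\omega)\mapsto(v,\omega)$ has Jacobian $1$. Fix $v$ modulo constants. The map from the constant and $\omega$ to $(g,\bar T,\bar\omega)$ is affine, and its linear part does not depend on $Y$ or $v$. So the Gaussian integral of the penalty is a constant. Under this Gaussian, with probability at least $1/2$, the quantities $\bar T$, $\bar\omega$ and the contributions of $g$ to $\chi_+\omega$ and to $T$ are small. In that case the proof of (2) gives $\|\zeta\|\le\delta$. This proves the first inequality. For the second, a matching $X=Y+v$ with small $\Lip(v)$ is determined by the image of one point, so there are at most $n$ of them.
\end{proof}

The linear part of $\A_Y$ has the form $\ip f\hz$, where $f=f_Y$ is a function on $\X$ with $\chi_+f=f$.

\begin{lem}\label{forces}
With probability at least $1-n^{-9}$, a sample $X$ is $\kappa$-admissible and $\|f_X\|_\infty\le\la^C\beta^{-1/2}$.
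\end{lem}

We call such configurations \emph{typical}.

\begin{proof}
For $z\in\T$, the number $f_X(z)$ is the derivative of $H$ along the area-preserving flow $\Phi_t$ of $U=\nabla^\perp\Delta^{-1}\chi\delta_z$. Apply \eqref{energy} with $u=\Phi_t-\mathrm{id}$ and $J_0=0$. We have $DU=O((1+|\cdot-z|)^{-2})$ and $Du-tDU=O(t^2(1+|\cdot-z|)^{-4})$, and likewise for higher derivatives. For admissible $X$ and $|t|\le c$ this gives
$$H(\Phi_tX)\le H(X)+tf_X(z)+\la^Ct^2 .$$
The flow preserves Lebesgue measure on $\T^n$. Hence the event that $X$ is admissible and $|f_X(z)|\ge s$ has probability at most $2e^{-\beta s^2/\la^C}$, for $s\le1$. Translating one particle gives the same bound for $f_X(x_j)$. Since $f_X$ is band-limited on $\T$, Bernstein's inequality reduces the supremum to $Cn$ points.
\end{proof}

\begin{lem}\label{positive}
If $Y$ is a perfect crystal, the quadratic part $Q$ of $\A$ satisfies $Q(\zeta)\ge c\|\zeta\|_2^2$ whenever $\bar\omega=0$.
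\end{lem}

\begin{proof}
Here $\E(Y)=0$ and $f=0$. Expand Proposition \ref{coercive} and \eqref{korn} to second order. This shows that the Hessian of $H$ controls $\|DIv\|_2^2$ and $\|\chi PIv\|_2^2$, and hence $\|PIv\|_2^2$. At the linear level $PT=Pw$. By \eqref{invert}, $Q$ therefore controls $\|\omega\|_2^2$ and $\|T\|_2^2$. Finally, $I\xi=T-M_1E-(Iu-u)$.
\end{proof}

\section{Diagrams}\label{diag}

A \emph{kernel} is a tensor-valued function $k(z_1,\dots,z_j)$ on $\X^j$, and its arguments are its \emph{legs}. A number $\mathrm w$ is a \emph{weight} for $k$ if, whenever a nonempty set of legs is fixed, the integral of $|k|$ over the other legs is at most $\mathrm w$. In particular $|k|\le \mathrm w$. We use three kinds of kernels.

\smallskip
\noindent$\bullet$ \emph{Local kernels} vanish unless their legs are within distance $\lst$ of each other. Near a $(\lst,\la^{-C_*})$-regular point they are given by a fixed rule, which involves only the particles within distance $\lst$ and commutes with isometries. We also require smoothness of this rule. Displace the particles of $\Lambda$ by $d$ and the legs by $Id$, where $\Lip(d)\le\la^{-C_*}$. Then the kernel keeps the weight $\mathrm w$, and its first two derivatives in $d$ have weight $\lst \mathrm w$.

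\smallskip
\noindent$\bullet$ \emph{Long kernels} are the convolution kernels $K(z_1-z_2)$ of $\chi^2P$, $K_1$, $K_2$ and $K_1\chi(bk)$, where $b\ge2$. They annihilate constants, and $K\chi_+=K$. A dyadic decomposition of the symbol gives
$$|K(z)|\le C(1+|z|)^{-2},\qquad K(z)=K_\infty(z)+O(1/n)\quad(|z|\le c\sqrt n).$$
Here the planar kernel $K_\infty$ commutes with isometries, and $|\nabla^jK_\infty|\le C(1+|z|)^{-2-j}$. We give long kernels the weight $C\la$.

\smallskip
\noindent$\bullet$ \emph{Sources} have one leg, a weight at least $\la^{-C_*}$, and squared $L^2$ norm at most $\lst(1+\E(Y))$. They may depend on $Y$ in any way. A source is either attached to a long kernel, or it is a vector or pseudoscalar field whose part on $\T$ has frequencies $|k|\le2$.

\smallskip
A \emph{diagram} is a connected graph of kernels with at most $C\la$ legs in all. Some legs are joined in pairs, contracted, and integrated over $\X$. The others are \emph{free}. The weight of a diagram is the product of the weights of its kernels.

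Fix one leg, and order the kernels so that each is joined to an earlier one. Integrating in reverse order shows that the absolute integral over all other legs is at most the weight. We call this the \emph{basic bound}.

\begin{lem}\label{diagram}
A diagram of weight $\mathrm w$ without free legs has the value
$$\alpha+O\big(\lst \mathrm w\,(1+\E(Y))\big),$$
where $\alpha$ does not depend on $Y$.
\end{lem}

\begin{proof}
Call a long kernel a \emph{bridge} if removing it disconnects the diagram.

\emph{Case 1: there are no bridges and no sources.} Insert $1=\sum_y\theta_y(z_1)$ at one leg. Insert also a smooth dyadic partition of unity in the variable $(1+\sum_j|z_j-y|^2)^{1/2}$. This writes the value as $\sum_R\sum_{y\in Y}\varphi_{R,y}$.

If $R\ge\lst$, then on the support of the $R$-th piece some long kernel has its legs at distance at least $R/\la^C$. It is not a bridge, so we may put it last in the ordering and use its pointwise bound. Hence, for all $R$,
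\begin{equation}\label{Rtwo}
|\varphi_{R,y}|\le\lst \mathrm w R^{-2}.
\end{equation}
The pieces with $R\ge c\sqrt n$ thus contribute $O(\lst \mathrm w)$. In the other pieces, replace each $K$ by $K_\infty$. By the same ordering argument, the total error is $n\cdot O(\lst \mathrm w/n)$.

At points $y$ which are $(\lst R,\la^{-C_*})$-regular, $\varphi_{R,y}$ is now an isometry invariant function of the nearby particles. Its first two derivatives in $d$ also satisfy \eqref{Rtwo}. To see this, substitute $z+Id(z)$ for each variable $z$. Derivatives of the Jacobians and the cutoffs cost $\la^C$. Derivatives of $K_\infty(z-z'+Id(z)-Id(z'))$ are still $O((1+|z-z'|)^{-2})$. Derivatives of local kernels cost $\lst$, and at most two kernels are differentiated.

The factor $R^{-2}$ in \eqref{Rtwo} cancels the factor $R^2$ in Lemma \ref{taylor}. We sum over the $O(\la)$ values of $R$ and use $S\le C\E$.

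\emph{Case 2: there is a bridge or a source.} Remove the bridges and detach the sources. The remaining components and the sources are the nodes of a tree, which has at least two leaves.

Consider a leaf that is not a source. It is a diagram $\tau(z)$ with one free leg, no bridges and no sources. Decompose it as $\sum_R\tau_R$, as in Case 1. The pieces with $R\ge c\sqrt n$ and the errors $K-K_\infty$ are $O(\lst \mathrm w_\tau/n)$ pointwise.

If the free leg lies in $\T$, then it is joined to a long kernel or to a band-limited source. We may therefore apply the multiplier $\chi(k/16)$ to each $\tau_R$. After this, $\tau_R$ is a constant isotropic tensor when $Y=\Lambda$. If the free leg lies in $Y$, then $\tau_R$ is a vector, and it vanishes when $Y=\Lambda$. By \eqref{ltwo} and \eqref{Rtwo}, there is an isotropic constant $\tau_0$ with
$$\|\tau-\tau_0\|_2\le\lst \mathrm w_\tau(1+\E(Y))^{1/2}.$$
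We may replace $\tau$ by $\tau-\tau_0$. Indeed, a long kernel annihilates $\tau_0$. If instead $\tau$ is joined directly to a source, then $\tau_0$ is a vector or a pseudoscalar, so it is zero.

A leaf that is a source satisfies the same $L^2$ bound by definition. Choose two leaves. By the basic bound and Schur's test, the rest of the diagram is an operator on $L^2$ with norm at most its weight. The lemma follows, with $\alpha=0$.
\end{proof}

\section{A normal form for the action}\label{normal}

Let $N$ be large and put $b=\la^{N+C}$, with a sufficiently large $C$. Call an edge \emph{strained} if $||e|-a|>b^{-10}$, and let $n_b(Y)$ be the number of strained edges. It is important below that the exponents $C$ do not depend on $N$.

\begin{prop}\label{nf}
Let $Y$ be admissible, with forces at most $b^{-10}$. For $\|\zeta\|\le\la^{-C}$,
\begin{equation}\label{nfeq}
\A(\zeta)=\ip f\hz+\ip\zeta{Q_0\zeta}+\sum_{k\ge2}V_k(\hz)+O\big(\lst n_b(Y)\|\zeta\|^2\big),
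\end{equation}
where the terms have the following properties.
\begin{enumerate}
\item $V_k$ is homogeneous of degree $k$. For $k\le\la$ it is a sum of tree diagrams with $O(k)$ legs, of which $k$ are free and carry $\hz$. The list of diagrams does not depend on $Y$. Their total weight is at most $\la^{Ck}$, and at most $\la^{-N}$ when $k=2$. For all $k$ we have $|V_k|\le n(\la^C\|\zeta\|)^k$.
\item $Q_0=1+\chi_+q_0\chi_+$ for a symmetric local kernel $q_0$. We have $c\le Q_0\le\la^C$ on $L^2(\X)$, and $Q_0^{-1}$ has norm at most $\la^C$ on $L^\infty(\X)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. (Expansion).} In \eqref{energy} and \eqref{action}, first regard $\xi$, $\omega$ and $F$ as independent variables, and $E$ as a given coefficient. The linear part of $J+ME$ is $T$. Our choice of penalty gives
$$\|PT\|_2^2+\|\chi|\nabla|^{-1}\curl T\|_2^2+n|\bar T|^2=\|\chi T\|_2^2+\ip T{(1-\chi^2)PT},$$
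and the right side has short range. So does the cross term in $\|g\|_2^2$. Hence
$$\A=L(\xi,F)+B(\xi,\omega,F)+\mu n\bar\omega^2+(\text{terms of degree}\ge3\text{ in }\xi,F),$$
where $L$ is linear, $B$ is quadratic, and both have range $\la^C$.

Now expand $M$ in powers of $DIv$, and expand $F$ by iterating \eqref{F}. Write $P=(1-\chi^2)P+\chi^2P$ and $E=E^\sharp+E^\flat$. By Proposition \ref{coercive}, $E^\flat$ is a source. The part of degree $k$ in $\zeta$ is a sum of at most $C^k$ trees. Each consists of $O(k)$ operations which are bounded by $\la^C$ on $C^{1/2}$. All derivatives fall on the $\theta_y$ or on band-limited fields. This gives the bound on $|V_k|$.

Cut each tree at its long kernels and sources. Insert $\chi_+$ at each cut and at each free leg, which changes nothing. A piece with $j$ legs involves $O(j)$ short-range operations. So it has a kernel bounded by $\la^{Cj}$, of range $Cj\la^5$. It depends on $Y$ only through $\theta_y$ and $E^\sharp$. For $j\le C\la$ it is therefore a local kernel of weight $\la^{Cj}$. This proves (1) for $k\ge3$.

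With $F_1=K_1\omega$, the quadratic part is
$$Q(\zeta)=B(\xi,\omega,F_1)+\ip\sigma{K_2\det F_1}+\mu n\bar\omega^2,$$
where the matrix field $\sigma$ is defined by $L(0,\chi_+F)=\ip\sigma F$.

\emph{Step 2. (The far field and the stress).} Call a point of $\X$ \emph{bad} if it is within distance $b^3$ of a strained edge, and \emph{good} otherwise. By \eqref{fjm}, in the disc of radius $10b^2$ about a good point, $Y$ is within $Cb^{-6}$ of a rigid copy of $\Lambda$. If a quadratic term of weight $\lst$ has one leg restricted to bad points, it is absorbed in the error in \eqref{nfeq}.

For $Y=\Lambda$, the field $E^\sharp$ vanishes at the particles, by symmetry. Since the forces are small, $|E^\flat|\le\la^C/b$ at all particles in the above disc. Let $\check\chi_+$ be the kernel of $\chi_+$. The sampling formula $E^\flat(z)=\sum_{y\in\Lambda}\check\chi_+(z-y)E^\flat(y)$ holds for every rigid copy of $\Lambda$. It shows that $|E^\flat|\le\la^C/b$ at good points.

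For $Y=\Lambda$, the field $\sigma$ is a constant isotropic matrix $\sigma_0$. Hence $|\sigma-\sigma_0|\le\la^C/b$ at good points. By \eqref{ltwo} and Proposition \ref{coercive}, $\|\sigma-\sigma_0\|_2^2\le\la^C\E(Y)$. Also, $K_2$ annihilates constants.

Up to permitted errors, we may thus replace $E^\flat$ in $B$ by the source $\chi_+(1_{\rm good}E^\flat)$, and $\sigma$ by the source $1_{\rm good}(\sigma-\sigma_0)$. The terms containing these sources have weight $\la^C/b$, and we put them in $V_2$. What remains of $B$ is the form $B^\sharp$ obtained by replacing $E$ with $E^\sharp$.

\emph{Step 3. (Long waves).} Insert $\chi_+$ at the legs of the terms of $B^\sharp$ that involve $F$. For $Y=\Lambda$, integrate their kernels over one $F$-leg. The result is a constant tensor, invariant under the point group. For the $(F,\xi)$ term it has rank $3$, so it vanishes. For the $(F,\omega)$ term it vanishes because of the factor $1-\chi$. For the $(F,F)$ term it is an isotropic quadratic form
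$$B_0(F)=\mu|F|^2+\mu'\operatorname{tr}F^2+\mu''(\operatorname{tr}F)^2 .$$
This defines $\mu$. Since $F_1$ is the gradient of a divergence free field,
$$\int B_0(F_1)+\mu n\bar\omega^2=\mu\|\chi\omega\|_2^2 .$$
It remains to treat $\tilde B(\xi,\omega,F_1)+\mu\|\chi\omega\|_2^2$, where $\tilde B=B^\sharp-\int B_0(\chi_+F)$.

Write $F_1=F'+F''$, where $F''=\chi(bk)F_1$. Then $F'$ is a local function of $\omega$, of range $b\la^5$ and weight $C\la$. In each term containing $F''$, we use $F''=\chi_+(bk)F''$ and move the multiplier $\chi_+(bk)$ onto the kernel $\tilde B(z,z')$. The new kernel is
$$b^{-2}\check\chi_+\Big(\frac{z-z'}b\Big)\int\tilde B(z'',z')\,dz''$$
plus a kernel of weight $\la^C/b$. The integral vanishes when $Y=\Lambda$, so it is $O(\la^C/b)$ when $z'$ is good. We put the part with $z'$ good in $V_2$, and the rest in the error. This completes $V_2$, and leaves
$$Q_1(\zeta)=\tilde B(\xi,\omega,F')+\mu\|\chi\omega\|_2^2=\ip\zeta{(1+q_1)\zeta}.$$
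Here $q_1=\chi_+q_1\chi_+$ is local, of weight $\la^C$ and range $b\la^C$. It involves only frequencies $|k|\le1/4$ of $\omega$.

For $Y=\Lambda$, the forms $Q$ and $Q_1$ are given by $3\times3$ matrix symbols on the Brillouin zone, which differ by $O(\la^{-N})$. By Lemma \ref{positive} on large tori, both symbols are at least $c$. Letting $k\to0$ in the $(\omega,\omega)$ entry shows that $\mu\ge c$.

The derivatives of order $j\le3$ of the symbol of $Q_1$ are at most $\la^C(|k|+1/b)^{-j}$. The same then holds for the inverse of $Q_1+t\chi_+^2$, when $0\le t\le\la^C$. By a dyadic decomposition, this inverse has norm at most $\la^C\log b\le\la^{C+1}$ on $L^\infty$.

\emph{Step 4. (A mass near the defects).} Let $t_0\le\la^C$ exceed twice the weight of $q_1$. Take a function $0\le t(z)\le t_0$ with Lipschitz constant $t_0b^{-3}$. Let it equal $t_0$ within distance $b^3$ of the bad points, and $0$ beyond distance $2b^3$. Put
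$$Q_0=Q_1+\chi_+t\chi_+ .$$
The added term is a permitted error.

Take a smooth partition $\sum_i\rho_i^2=1$ with bounded overlap, where $\rho_i$ is supported in a disc of radius $b^2$ and $|\nabla\rho_i|\le Cb^{-2}$. For each disc we choose an operator $Q^{(i)}\ge c$ whose inverse has norm at most $\la^C$ on $L^\infty$.

If the disc contains a bad point, take $Q^{(i)}=1+t_0\chi_+^2+q_1$. The bounds follow from a Neumann series, since $(1+t_0\chi_+^2)^{-1}q_1=q_1/(1+t_0)$. Otherwise, identify the nearby particles with a rigid lattice. Take the operator $Q_1+t\chi_+^2$ of that lattice, with $t$ frozen at the centre of the disc.

In both cases $Q_0\rho_i-\rho_iQ^{(i)}$ has weight $O(\la^C/b)$. Hence $\sum_i\rho_i(Q^{(i)})^{-1}\rho_i$ inverts $Q_0$ on $L^\infty$ up to $O(\la^C/b)$. Likewise $Q_0=\sum_i\rho_iQ^{(i)}\rho_i+O(\la^C/b)$ on $L^2$. This proves (2).
\end{proof}

\section{The free energy of the vibrations}\label{free}

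Put
$$\eta_0=\la^{C_1}\beta^{-1/2},\qquad\eta=\la\eta_0,\qquad\delta=\la^{C_2}\beta^{-1/2}.$$
We choose $C_1\ge2$ large, and then $C_2$ large, both independently of $N$. Next we choose $N$, and finally $A$. For $\|\zeta\|\le\delta$, the terms with $k>\la$ in \eqref{nfeq} are smaller than any power of $1/n$. We drop them and write $V=\sum_{2\le k\le\la}V_k$.

Call $Y$ a \emph{centre} if it is admissible, its forces are at most $\eta_0$, and
\begin{equation}\label{centre}
H(X')\ge H(Y)-\lst(1+\E(Y))/\beta\qquad\text{whenever }\dist(Y,X')\le\eta .
\end{equation}
The exponent $C_*$ here is the one given by the next proof. Minimizers of $H$ are centres.

\begin{lem}\label{quench}
For each typical $X$ there is a centre $Y$ with $\dist(X,Y)\le\eta_0$.
\end{lem}

\begin{proof}
Use the coordinates at $X$. On $\{\|\zeta\|\le\delta\}$, the Hessian of $V$ has weight $O(\la^{-N})$. So $\ip f\hz+\ip\zeta{Q_0\zeta}+V$ is convex there. By Proposition \ref{nf}(2), the equation $2Q_0\zeta=-\chi_+(f+\nabla V(\hz))$ can be solved by contraction in $L^\infty$. Its solution $\zeta^*$ is the minimum point, and $\|\zeta^*\|\le\la^C\beta^{-1/2}$.

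Put $Y=X(\zeta^*)$. By Lemma \ref{chart}(1), $\dist(X,Y)$ and the forces of $Y$ are at most $\eta_0$, and $Y$ is admissible.

Let $\dist(Y,X')\le\eta$. Represent $X'$ by some $\zeta$ as in Lemma \ref{chart}(2). The penalty is nonnegative, so \eqref{nfeq} gives
$$H(X')-H(Y)\ge\A_X(\zeta)-\A_X(\zeta^*)\ge-\lst(1+n_b(X))\delta^2 .$$
Since $\eta_0$ is much smaller than $b^{-10}$, every strained edge of $X$ corresponds to a place where $Y$ has an edge with $||e|-a|\ge b^{-10}/2$. Thus $n_b(X)\le Cb^{20}S(Y)$, and \eqref{centre} follows.
\end{proof}

The next proposition is the heart of the proof.

\begin{prop}\label{phonon}
There is a number $\Phi_{n,\beta}$ such that, for every centre $Y$,
$$\log\int_{\|\zeta\|\le\delta}e^{-\beta\A_Y}\,d\zeta=\Phi_{n,\beta}+O\big(\lst(1+\E(Y))\big).$$
\end{prop}

\begin{proof}
Write $\mathcal R$ for any quantity which is $O(\lst(1+\E(Y)))$. Since $n_b(Y)\le Cb^{20}\E(Y)$, the error in \eqref{nfeq} contributes $\mathcal R$.

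\emph{Step 1. (The linear term).} Let $f'$ be obtained by truncating the components of $f$ at $\pm s$, where $s=\la^{-N}\beta^{-1/2}$. We have $\A(\zeta)\le\ip f\zeta+\la^C\|\zeta\|_2^2+\mathcal R/\beta$. Take $\zeta=-\la^{-C'}f'$ with $C'$ large. By \eqref{centre} and Lemma \ref{chart}(1), $\A(\zeta)\ge-\mathcal R/\beta$. Since $\|f'\|_2^2\le\ip f{f'}$, it follows that $\beta\ip f{f'}=\mathcal R$. Therefore
$$\beta\|f'\|_2^2=\mathcal R,\qquad \beta\delta\|f-f'\|_1\le\beta\delta s^{-1}\ip f{f'}=\mathcal R .$$
So we may replace $f$ by $f'$. Applying $\chi(k/8)$ to the part of $f'$ on $\T$ does not change $\ip{f'}\hz$. After this, $\sqrt\beta f'$ is a source of weight $C\la^{-N}$.

\emph{Step 2. (The Gaussian factor).} Let $\gamma$ be the Gaussian measure with density proportional to $e^{-\beta\ip\zeta{Q_0\zeta}}$. Put $\psi=\sqrt\beta\,\hz$. Its covariance is $\mathcal C=\frac12\chi_+Q_0^{-1}\chi_+$, which has weight $\la^C$.

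On the interval $[c,\la^C]$, the functions $1/x$ and $\log x$ are within $e^{-\la^3}$ of polynomials of degree $\la^{C'}$. Hence $\mathcal C$ and $\log Q_0$ are local kernels, up to negligible errors. Use the $\theta_y$ to write $\operatorname{tr}\log Q_0$ as a sum over the particles. By Lemma \ref{taylor}, it equals a constant plus $\mathcal R$. This disposes of the normalization of $\gamma$.

\emph{Step 3. (The field stays small).} Let $\ell=\sqrt\beta\,\delta=\la^{C_2}$. We must estimate $\log\int_{\|\psi\|_\infty\le\ell}e^{-W}d\gamma$, where
$$W(\psi)=\ip{\sqrt\beta f'}\psi+\sum_{2\le k\le\la}\beta^{1-k/2}V_k(\psi).$$
The part of $W$ of degree $k$ has weight at most $\la^{-Nk/3}$, because $A$ is large.

Take a smooth $1$-Lipschitz function which is the identity on $[-\ell,\ell]$ and is bounded by $2\ell$. Apply it to each component of $\psi$, and let $\tilde W$ be the resulting modification of $W$. For $N$ large, $\|\nabla\tilde W\|_\infty\le1$ everywhere.

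For $0\le t\le1$, let $\bfE_t$ be expectation for the probability measure proportional to $e^{-t\tilde W}\gamma$. Shifting $\psi$ by $h\,\mathcal C(z,\cdot)$ gives, for each component,
$$\bfE_te^{h\psi(z)}\le\exp\big(\la^C(h^2+|h|)\big),\qquad h\in\R .$$
By Bernstein's inequality and the choice of $C_2$, the event $\|\psi\|_\infty>\ell$ has probability at most $e^{-\la^3}$. It therefore suffices to estimate
$$\log\int e^{-\tilde W}d\gamma=-\int_0^1\bfE_t\tilde W\,dt .$$
For the same reason, we may ignore the modification of $W$ inside expectations of polynomials of degree at most $3\la$.

\emph{Step 4. (Integration by parts).} We use the formula
$$\bfE_t[\psi(z)\Pi]=\int_\X\mathcal C(z,z')\,\bfE_t\big[\nabla_{z'}\Pi-t\,\Pi\,\nabla_{z'}\tilde W\big]\,dz' ,$$
in the manner of \cite{BFLLS}. Start with one of the trees in $W$, and apply the formula to its first free leg. That leg becomes joined through $\mathcal C$ either to another free leg, or to a leg of a new tree from $-tW$. The diagram stays connected. Repeat the procedure. Let $p$ be the total degree of the trees used so far. Stop when there are no free legs, or as soon as $p>\la$.

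At each step there are at most $3\la^2$ choices of legs and degrees. A history of total degree $p$ has at most $p$ steps. Hence these histories have total weight at most $(3\la^2\la^C\la^{-N/3})^p$. For $N$ large this is at most $(\la\ell)^{-p}$.

By the basic bound, the histories with $p>\la$ contribute at most $Cn\la^{-\la}=o(1)$. The other histories are diagrams without free legs. Their list does not depend on $Y$, and their total weight is at most $1$. By Lemma \ref{diagram}, their sum is a constant plus $\mathcal R$. Integrating in $t$ finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{general}]
Suppose first that $\beta\le n^4$. Assign to each typical $X$ a centre $Y(X)$, by Lemma \ref{quench}. Fix $s\ge\E_n^*$. Divide the centres with $s\le\E<2s$ into classes by Lemma \ref{count}, with parameter $\eta_0$. Choose one centre in each class. If $Y(X)$ belongs to the class of the chosen centre $Y$, then $\dist(Y,X)\le C\eta_0\le\eta$.

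Use the first inequality of Lemma \ref{chart}(3) at each chosen centre. To bound the partition function from below, use the second inequality at a minimizer. By Proposition \ref{phonon}, the constants $c_{n,\beta}$ and $\Phi_{n,\beta}$ cancel. So the probability that $X$ is typical and $s\le\E(Y(X))<2s$ is at most
$$\exp\Big(C\la\big(1+s/\eta_0^2\big)+\lst(1+s)-\beta(s-\E_n^*)\Big).$$

With this value of $C_*$, put $s_0=(1+1/\la)\E_n^*+\la^{C_*+4}/\beta$. For $s=2^js_0$ we have $s-\E_n^*\ge s/(2\la)$. Since $\eta_0^2\ge\la^4/\beta$ and $A$ is large, the exponent is at most $-\beta s/(4\la)\le-2^j\la^2$. Sum over $j\ge0$. With probability at least $1-n^{-8}$ we obtain
\begin{equation}\label{result}
\E(Y(X))\le(1+1/\la)\E_n^*+\lst/\beta,\qquad \dist(Y(X),X)\le\eta .
\end{equation}

Suppose next that $\beta\ge n^4$. Move the points of a minimizer independently and uniformly in discs of radius $\beta^{-1/2}$. The mean energy rises by at most $Cn/\beta$, so Jensen's inequality gives $Z_n^\beta\ge(c/\beta)^ne^{-\beta\min H}$. Hence $\bfP_n^\beta(\E>\E_n^*+s)\le(Cn\beta)^ne^{-\beta s}$. We take $s=\beta^{-0.7}$ and $Y=X$.

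In both cases, a non-hexagonal cell of $X$ forces a nearby edge of $Y$ with $||e|-a|\ge c$. The number of such cells is thus at most $C(\E_n^*+\beta^{-1/2})$. It is an integer, so it is at most $2C\E_n^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Now $\E_n^*=0$, so the configuration $Y$ found above has $S(Y)=o(1)$. All its triangles are almost equilateral, and the developing map $\Theta$ is a homeomorphism of the plane. The periods act on $\Lambda$ by orientation preserving symmetries without fixed points, that is, by translations. Hence $\Theta$ is the sum of a periodic function and a linear map $z\mapsto\alpha z+\alpha'\bar z$ of determinant $1$.

This linear map takes $\sqrt n\,\Lambda$ into $\Lambda$. Therefore $\sqrt{-3n}\,\alpha'\in\mathbb Z[e^{i\pi/3}]$. On the other hand $\alpha'$ is the mean of $\bar\partial\Theta$, so $n|\alpha'|^2\le CS(Y)=o(1)$. Thus $\alpha'=0$, and the linear map is a rotation. By \eqref{korn}, $Y=Y_0+v$, where $Y_0$ is a perfect crystal and $\|Dv\|_2^2\le C\E(Y)$. There are at most $Cn$ perfect crystals up to translation.

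We use the discrete Sobolev inequality
\begin{equation}\label{sob}
|v_x-v_y|\le C\sqrt\la\,\|DIv\|_2 .
\end{equation}
If $\beta\ge n^4$, it gives $|v_x-v_y|\le C\sqrt\la\,\beta^{-0.35}\le\beta^{-1/3}$, and we are done.

If $\beta\le n^4$, then \eqref{result} gives $\dist(Y_0,X)\le\eta'=\lst\beta^{-1/2}$. Use the coordinates at $Y_0$, with $\delta'=\la^C\eta'$. Let $\nu$ be the probability measure proportional to $e^{-\beta\A}$ on the convex set $\{\|\zeta\|\le\delta'\}$. By Lemma \ref{positive}, the bound $\mu\ge c$, and Step 1 of Proposition \ref{nf}, the Hessian of $\A$ is at least $c-\la^C\delta'\ge c/2$ on this set.

By \eqref{F} and \eqref{sob}, $v_x-v_y$ is a $C\sqrt\la$-Lipschitz function of $\zeta\in L^2$. Its $\nu$-mean is zero, because $\nu$ is invariant under lattice translations. Gaussian concentration for uniformly log-concave measures gives
$$\nu\Big(\max_{x,y}|v_x-v_y|>\la^2\beta^{-1/2}\Big)\le e^{-c\la^3}.$$
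By Lemma \ref{chart}(3), the corresponding Gibbs probability on $\{\dist(Y_0,\cdot)\le\eta'\}$ is at most $2n$ times larger. Summing over $Y_0$ proves the theorem. In this range of $\beta$ we have obtained the better bound $\la^2\beta^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $\mathcal O$ be the event in question, and let $X\in\mathcal O$. Move one particle $x_j$ by $\pm(a/2,0)$. Along this segment it stays at distance at least $0.4a$ from the others.

The second derivatives of $h_j$ are bounded on the segment. Indeed, this holds for the perfect crystal, and the displacements change them by at most $C\sum_{k\ne j}|y_k-y_j|^{-3}\le C$. So one of the two signs raises $H$ by at most $C$.

After the move there is a pair at distance less than $0.9a$, and every such pair contains $x_j$. Hence each resulting configuration arises in at most four ways. The moves preserve Lebesgue measure, so $ne^{-C\beta}\bfP_n^\beta(\mathcal O)\le4$.
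\end{proof}

\section{Concluding remarks}\label{concl}

Theorem \ref{main} and Proposition \ref{sharp} place the threshold for perfect freezing between $c\log n$ and $(\log n)^A$. We have not reached the exponent $1$ suggested by \cite{AR}. Powers of $\log n$ are lost, among other places, whenever a singular integral is estimated in the uniform norm.

\begin{conj}
There is $C$ such that, on commensurate tori with $\beta\ge C\log n$, all Voronoi cells are hexagons with probability tending to one.
\end{conj}

We have not treated a droplet in an external field, where the boundary and a variable density can create defects already at zero temperature. Nor do we settle whether there is a phase transition at finite $\beta$. For fixed large $\beta$, Theorem \ref{main} says that large commensurate samples with up to $\exp(\beta^{1/A})$ particles are single crystals. At small $\beta$, Boursier and Lebl\'e \cite{BL} have established a fluid phase.

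Earlier results for $\beta\gtrsim\log n$ concern separation and discrepancy \cite{A,AR,MR}; see \cite{AMR} for the perfect freezing transition on the line. The local laws of \cite{AS} hold at all temperatures, but they do not exclude defects. The comparison of energy with entropy that we used for $\beta\ge n^4$ appears in \cite{BH} for the sphere. At zero temperature, Muratov and Simon \cite{MS} announce uniqueness and rigidity of the minimizers on compatible tori. Order at fixed positive temperature has been proved for elastic models in which the defects are restricted, or are added to a harmonic lattice \cite{HMR,Au,GT}. In the present setting no reference lattice is given, all defects are allowed, and the interaction is the exact Coulomb interaction.

\end{document}
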